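\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The volume preserving Gottschalk conjecture]
{Monopoles, cobordisms, and the volume preserving Gottschalk conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no smooth volume preserving flow on the three-sphere is minimal.
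\end{abstract}

\maketitle

\section{Introduction\label{sec:intro}}

A flow on a closed manifold is called {\bf minimal} if all of its orbits are dense. Gottschalk asked in \cite{gott58} whether the three-sphere carries a minimal flow. The expected negative answer is known as the {\bf Gottschalk conjecture}, see also \cite{smal00}. It cannot be reached by way of closed orbits, because K.~Kuperberg \cite{kupe94} constructed smooth flows on $S^3$ that have none.

For Reeb flows the Weinstein conjecture does predict closed orbits. Hofer \cite{hofe93} found them on $S^3$ by showing that holomorphic curves must escape along a cylindrical end, and Taubes \cite{taub07} found them on all closed three-manifolds. Suhr and Zehmisch \cite{sz17} extended Hofer's mechanism to the concave boundary of any symplectic cobordism with an essential family of holomorphic spheres.

Beyond Reeb flows lies the class of all volume preserving flows. Here closed orbits can be absent, at least in low regularity \cite{kupe96}. Fish and Hofer \cite{fh23} discovered that escaping curves still detect proper closed invariant sets. They deduced that no compact regular energy surface in $\R^4$ is minimal, and Prasad \cite{pras24} showed that such a surface is densely filled by proper closed invariant sets. Taubes \cite{taub09} excluded unique ergodicity for flows of non-zero helicity. As far as we know, the existing results on non-minimality need a condition of contact or stable type, or an embedding of the flow into a special symplectic manifold. We remove these conditions on $S^3$.

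\begin{thm}
\label{thm:main}
Every smooth vector field on $S^3$ that preserves a smooth volume form has an orbit that is not dense.
\end{thm}

\begin{rem}
The theorem fails on some integral homology spheres, see Section \ref{subsec:horo}. We make no claim about closed orbits, or about flows without an invariant volume form.
\end{rem}

\begin{cor}
\label{cor:quot}
No smooth volume preserving flow on a spherical space form $S^3/\Gamma$ is minimal.
\end{cor}

\begin{cor}
\label{cor:ham}
Let $H$ be a smooth function on an arbitrary symplectic four-manifold. Every regular level of $H$ that is diffeomorphic to a spherical space form contains a non-empty proper closed invariant subset.
\end{cor}

The proof has the same overall shape as the one in \cite{sz17}: if curves do not escape, a degree is defined, and it can be computed in two incompatible ways. We first show that curves cannot escape along the cylinder over a minimal flow. The intersection argument behind this is an idea of Fish and Hofer \cite{fh23}. Our version needs no genus bound.

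The main difficulty is that an abstract flow comes with neither a cobordism nor holomorphic spheres. We therefore work on $\R\times S^3$ itself and count those Seiberg--Witten monopoles whose limit curves stay away from the ends. The passage from monopoles to curves is due to Taubes \cite{taub96,taub99}; we derive the weak local form that we need. We then attach necks that lead to copies of $\C^2$ and absorb symplectic volume. The first of them is a folded toric model as in \cite{gs09}. The count equals $1$ for the unmodified cylinder and $0$ once a round sphere has been stretched. This last step is modelled on the way Kronheimer and Mrowka \cite{km97} exclude taut foliations on manifolds of positive scalar curvature.

Section \ref{sec:def} contains the definitions and Section \ref{sec:ex} the applications. The bounds for curves are proved in Section \ref{sec:curves}. Sections \ref{sec:mono} and \ref{sec:cob} describe the monopoles and the four-manifolds on which they are counted. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

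\section{Definition\label{sec:def}}

\subsection{The cylinder\label{subsec:cyl}}

Let $X$ be a volume preserving vector field on $Y=S^3$. We may assume that $X$ has no zeros. The two-form $\omega=i_X\mathrm{vol}$ is closed, so $\omega=\rmd\lambda$. Fix a flow box $U=D\times(-a,a)$ with coordinates $(z_1,\tau)$, $z_1\in D\subset\C$, in which $X=\partial_\tau$ and $\omega$ is the area form of $D$. Choose a one-form $\eta$ with $\eta(X)=1$ and $\eta|_U=\rmd\tau$.

Denote by $s$ the first coordinate on $\R\times Y$. Choose a translation invariant almost complex structure $J$ with $J\partial_s=X$ that restricts to an $\omega$-compatible structure on $\ker\eta$, the standard one over $U$. Then $z_1$ and $z_2=s+\rmi\tau$ are holomorphic coordinates on $\R\times U$. We call $\R\times Y$, equipped with $J$, the form $\omega+\rmd s\wedge\eta$ and the resulting metric, the {\bf cylinder}. Both $\omega$ and $\rmd s\wedge\eta$ are non-negative on complex lines. The products of $\R$ with the orbits of $X$ are holomorphic and are called {\bf leaves}.

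\subsection{Curves}

A {\bf curve} in an almost complex four-manifold is a locally finite sum of closed irreducible holomorphic subvarieties with positive integer multiplicities. We regard it as a closed current. We use the following standard facts.
\begin{itemize}
\item A closed integral current whose oriented tangent planes are almost everywhere complex lines is a curve \cite{rt09}.
\item A curve through the centre of a small ball has area in that ball bounded below by a constant times the squared radius ({\bf monotonicity}).
\item A sequence of curves with locally bounded area has a subsequence that converges to a curve, as currents and locally in the Hausdorff sense.
\item Curves without common components meet in a discrete set, and positively.
\end{itemize}
The {\bf energy} of a curve $T$ in the cylinder is $\int_T\omega$. Its translate by $t$ in the $s$-direction is written $T+t$.

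\section{Examples and Applications\label{sec:ex}}

\subsection{Horocycle flows\label{subsec:horo}}

Let $\Gamma\subset\mathrm{PSL}_2(\R)$ be the $(2,3,7)$ triangle group. The quotient $\Gamma\backslash\mathrm{PSL}_2(\R)$ is an integral homology sphere. Its horocycle flow preserves volume and is minimal \cite{hedl36}. So no argument that uses only the homology of $S^3$ can prove Theorem \ref{thm:main}. We shall use positive scalar curvature.

\subsection{Finite quotients and energy surfaces}

Suppose that a flow on $S^3/\Gamma$ is minimal, and let $M$ be a minimal set of the lifted flow. Then $M$ projects onto $S^3/\Gamma$, so its finitely many $\Gamma$-translates cover $S^3$. Any two of them are equal or disjoint. As $S^3$ is connected, $M=S^3$. This reduces Corollary \ref{cor:quot} to Theorem \ref{thm:main}. Corollary \ref{cor:ham} follows because a Hamiltonian flow preserves the Liouville volume of each regular level.

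\section{Curves in the cylinder\label{sec:curves}}

From now on we assume that the flow of $X$ is minimal.

\subsection{Growth of area}

\begin{lem}
\label{lem:growth}
For every $\chi\in C^\infty(Y)$ there is a constant $C$ with the following property. If a curve $T$ is defined near $[a,b]\times\supp\chi$ and has energy at most $E$ there, then $\ell(s)=\int_{T\cap(\{s\}\times Y)}\chi^2\eta$ satisfies
\[
\ell(s')\leq\rme^{C|s-s'|}\big(\ell(s)+CE\big)
\]
for almost all $s,s'\in[a,b]$.
\end{lem}

\begin{proof}
On complex lines we have $|\rmd\eta|\leq C(\rmd s\wedge\eta+\omega)$ and $|\rmd\chi\wedge\eta|^2\leq C\,(\rmd s\wedge\eta)\cdot\omega$. Hence $|\rmd(\chi^2\eta)|\leq C(\chi^2\rmd s\wedge\eta+\omega)$. The integral of $\chi^2\rmd s\wedge\eta$ over a slab is $\int\ell\,\rmd s$. Now apply Stokes's theorem and Gronwall's inequality.
\end{proof}

\begin{lem}
\label{lem:low}
Let $T_n$ be curves, defined on slabs that exhaust $\R\times Y$, that meet $\{0\}\times Y$. Assume that their energy on each bounded slab tends to zero. Then the area $M_n$ of $T_n$ in $\{|s|<1\}$ tends to infinity. A subsequence of $T_n/M_n$ converges to a current $(\partial_s\wedge X)\,\rmd s\otimes m$, where $m$ is an invariant measure of full support.
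\end{lem}

\begin{proof}
By monotonicity $M_n$ is bounded below. By Lemma \ref{lem:growth} the currents $T_n/M_n$ have locally bounded mass. A limit is non-zero, closed and positive, and it has zero energy. It is therefore $\partial_s\wedge X$ times a measure. Closedness says that this measure is invariant under $\partial_s$ and $X$, so by minimality its support is $\R\times Y$. If $M_n$ were bounded along a subsequence, we would obtain a curve with this support, which is absurd.
\end{proof}

For the same reason no curve in a slab has a component tangent to the leaves. Hence every curve meets every local leaf in a discrete set. Moreover there are no compact curves, since these would have zero energy by Stokes's theorem.

\subsection{A priori bounds on the height}

\begin{prop}
\label{prop:height}
For every $L$ there is $K_0$ with the following property. Let $T$ be a curve in $(0,\infty)\times Y$ on which $s$ is bounded. If its energy and its area in $(0,3)\times Y$ are at most $L$, then $T\subset\{s<K_0\}$.
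\end{prop}

\begin{proof}
Suppose that $T_n$ are such curves whose maximal heights $b_n$ tend to infinity. As there are no compact curves, $T_n$ meets all levels in $(0,b_n]$. Apply Lemma \ref{lem:growth} upwards from $(0,3)$ and downwards from above $b_n$. After passing to a subsequence we get
\[
T_n\longrightarrow S\ \text{ in }(0,\infty)\times Y,\qquad
T_n-b_n\longrightarrow P\ \text{ in }\R\times Y .
\]
Both limits have finite energy. The curve $S$ meets all positive levels and $P$ meets all negative levels. We count the intersections of $T_n$ with translates of $S$.

{\it Upper bound.} Each vertical line meets $S$ in a discrete set, so a given point lies on $S+t$ for only countably many $t$. Hence there is $t_0\in(0,1)$ such that $S$ and $S+t_0$ have no common component in $(1,3)\times Y$. They are then disjoint over some compact interval $I\subset(1,3)$. There is $\delta_0>0$ such that $T_n$ and $S+t$ stay $\delta_0$ apart over $I$, for large $n$ and $|t-t_0|<\delta_0$.

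For such $n$ and $t$ the coarea formula gives a level $s_1\in I$ at which the slices of both curves are cycles of uniformly bounded length. By the Gauss integral their linking number in $S^3$ is uniformly bounded. The curves have no common component above $s_1$, since such a component would be compact. The part of $T_n$ in $\{s\geq s_1\}$ is a compact chain, so its intersection number with $S+t$ is, up to sign, this linking number. By positivity of intersections,
\begin{equation}
\label{eq:upper}
\#\big(T_n\cap(S+t)\cap\{s>3\}\big)\leq C ,
\end{equation}
counted with multiplicities, with $C$ independent of $n$ and $t$.

{\it Lower bound.} Lemma \ref{lem:low}, applied to the curves $P+n$, shows that $P$ meets $\R\times U$. Centre the coordinates $(z_1,z_2)$ at a point of $P$. As $P\cap\{z_1=0\}$ is discrete, there are $\delta\in(0,\delta_0)$ and $\delta'>0$ such that $P$ misses $\{|z_1|\leq\delta',\ \delta\leq|z_2|\leq5\delta\}$. For large $n$ the curve $T_n-b_n$ is then given, in $\{|z_1|<\delta',\ |z_2|<5\delta\}$, by a monic polynomial $f_n$ in $z_2$ with holomorphic coefficients and with roots in $\{|z_2|<\delta\}$. After passing to a subsequence the degree $d\geq1$ is constant and the coefficients converge. The averages
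\[
u_n(z_1,z_2)=\frac1{2\delta}\int_{-\delta}^{\delta}\log|f_n(z_1,z_2+t)|\,\rmd t
\]
are continuous and converge locally uniformly to a function $u$.

Let $\chi=\chi_1(z_1)\chi_2(z_2)$ be a cut-off function in this bidisc with $\chi_1\not\equiv0$ and $\chi_2=1$ on $\{|z_2|\leq3\delta\}$. Put $S_n=S+t_0-b_n$. By the Poincar\'e--Lelong formula, $\int_{S_n}u_n\,\rmd\rmd^c\chi$ is the average over $|t|<\delta$ of the $\chi$-weighted number of intersections of $T_n-b_n-t$ with $S_n$. By \eqref{eq:upper} it is bounded.

On the other hand, Lemma \ref{lem:low} applies to $S_n$. In the bidisc a subsequence of $S_n/M_n$ converges to integration over the planes $\{z_1=\mathrm{const}\}$ against a measure $m'$ of full support. On each of these planes $\int u\,\rmd\rmd^c\chi_2=d$. Therefore
\[
\frac1{M_n}\int_{S_n}u_n\,\rmd\rmd^c\chi\longrightarrow d\int\chi_1\,\rmd m'>0 .
\]
Since $M_n\to\infty$, this is a contradiction.
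\end{proof}

Reversing the signs of $s$, $X$ and $\eta$ gives the same statement for the negative end.

\section{Monopoles\label{sec:mono}}

\subsection{The equations}

Let $W$ be a connected sum of copies of $S^1\times S^3$, with a spin structure, a metric and a self-dual two-form $\Omega$. The form $\Omega$ need not be closed and may have zeros. For a positive spinor $\Psi$ define the self-dual form $q(\Psi)$ by $\langle\rmi\,\zeta\cdot\Psi,\Psi\rangle=\langle\zeta,q(\Psi)\rangle$ for all self-dual $\zeta$. Then $|q(\Psi)|=\sqrt2\,|\Psi|^2$. For a connection $a$ on the trivial Hermitian line bundle put $F=\rmi F_a$. This is an exact real two-form. A {\bf monopole} is a solution of
\begin{equation}
\label{eq:sw}
D_a\Psi=0,\qquad F^+=\tfrac r2\big(\Omega-q(\Psi)\big)+\varpi ,
\end{equation}
where $r\geq1$ and $\varpi$ is a smooth self-dual form. For any function $\chi$ the Weitzenb\"ock formula gives
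\begin{multline}
\label{eq:weitz}
\int\chi^2F\wedge\Omega=\int|\nabla(\chi\Psi)|^2+\tfrac r2\chi^2|\Omega-q(\Psi)|^2\\
+\chi^2\langle\varpi,\Omega-q(\Psi)\rangle+\big(\tfrac14\chi^2\scal-|\rmd\chi|^2\big)|\Psi|^2 .
\end{multline}
Put $\EE=\int F\wedge\Omega$ and let $\scal^-$ be the negative part of the scalar curvature. Assume that $\EE$ is bounded above and that $\Omega$, $\scal^-$ and $\varpi$ are bounded in $L^2$. Taking $\chi=1$ and using $\|F\|^2=2\|F^+\|^2$ we obtain
\begin{equation}
\label{eq:energy}
\int|\nabla\Psi|^2+r|\Omega-q(\Psi)|^2+r^{-1}|F|^2\leq C .
\end{equation}
In particular $q(\Psi)-\Omega\to0$ in $L^2$ as $r\to\infty$. Thus \eqref{eq:weitz} yields
\begin{equation}
\label{eq:core}
\int\chi^2F\wedge\Omega\geq-\big\|\chi^2\scal^-+|\rmd\chi|^2\big\|_{L^2}\,\|\Omega\|_{L^2(\supp\chi)}-o(1).
\end{equation}

\subsection{Limit curves}

On the open set where $f=|\Omega|/\sqrt2$ is positive, $\Omega$ and the metric determine an almost complex structure $J$. There the twisted spinor bundle is $(\C\oplus K^{-1})\otimes E$ for a line bundle $E$. The section $\Psi_0=(\sqrt f,0)$ of $\C\oplus K^{-1}$ satisfies $q(\Psi_0)=\Omega$. There is a unique connection $A_0$ on $K^{-1}$ for which $\Psi_0$ solves the Dirac equation, cf.\ \cite{km97}. Put $F_0=\frac\rmi2F_{A_0}$. Then
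\[
B=F-F_0
\]
is $\rmi$ times the curvature of the induced connection on $E$.

\begin{prop}
\label{prop:limit}
Consider a sequence of monopoles with $r\to\infty$ that satisfy \eqref{eq:energy} uniformly, with $\varpi$ bounded in $L^2$. Let $O$ be an open set on which the metrics and the forms $\Omega$ converge in $C^\infty_{\mathrm{loc}}$, with nowhere vanishing limit form. Then a subsequence of $B/2\pi$ converges as currents to a possibly empty curve $T$ in $O$, and $\int_T\Omega<\infty$.
\end{prop}

\begin{proof}
All statements below are local in $O$. Write $\Psi=\alpha\Psi_0+\Psi_1$ with $\Psi_1\perp\Psi_0$, and put $\beta=|\Psi_1|/\sqrt f$. Then
\begin{equation}
\label{eq:pot}
|\Omega-q(\Psi)|^2=2f^2\big((1-|\alpha|^2)^2+2\beta^2+2|\alpha|^2\beta^2+\beta^4\big).
\end{equation}
So $1-|\alpha|^2$, $\Psi_1$ and $|\alpha|\Psi_1$ tend to zero in $L^2$, while $\nabla\alpha$ and $\nabla\Psi_1$ are bounded in $L^2$. The Dirac equation gives $\bar\alpha\nabla\alpha\cdot\Psi_0=-\bar\alpha D\Psi_1$. Integration by parts shows that the right hand side tends to zero as a distribution. So does $\mathrm{Re}(\bar\alpha\nabla\alpha)=\frac12\rmd|\alpha|^2$. Clifford multiplication on $\Psi_0$ is injective on imaginary one-forms, so $j=\mathrm{Im}(\bar\alpha\nabla\alpha)$ tends to zero as well. The Jacobian $\mathcal J=B+\rmd j$ satisfies
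\begin{equation}
\label{eq:jac}
|\mathcal J|\leq|\nabla\alpha|^2+\big|1-|\alpha|^2\big|\,|B| .
\end{equation}

{\it Integrality.} The integrals of $|\nabla\alpha|^2+r^{-1}|B|^2+r(1-|\alpha|^2)^2$ are bounded. On a closed manifold, and for $|\alpha|\leq1$, such a bound implies that a subsequence of the Jacobians converges to $2\pi$ times an integral cycle \cite[Theorem 1.2]{pps24}. This applies locally. Truncate $\alpha$, which changes $j$ by a term tending to zero in $L^1$. Then restrict to a coordinate cube, extend to a torus by reflections, and smooth. Hence $\mathcal J$ and $B$ subconverge to $2\pi T$ for a closed integral current $T$.

{\it Positivity.} Let $\chi$ be supported in a ball. In the expansion of $|\nabla\Psi|^2$ the mixed terms are a contraction of $\bar\alpha\nabla\alpha$ with a smooth tensor, a term bounded by $C|\nabla\alpha||\Psi_1|$, and $2\,\mathrm{Re}\langle\alpha\nabla\Psi_0,\nabla\Psi_1\rangle$. All three tend to zero as distributions, the last by integration by parts. Subtract from \eqref{eq:weitz} the Weitzenb\"ock formula for $\Psi_0$. This gives
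\begin{equation}
\label{eq:cal}
\int\chi^2B\wedge\Omega=\int\chi^2\big(f|\nabla\alpha|^2+|\nabla\Psi_1|^2+\tfrac r2|\Omega-q(\Psi)|^2\big)+o(1).
\end{equation}
The forms $B/\sqrt r$ are bounded in $L^2$ and tend to zero as currents. By Rellich's lemma they have primitives on the ball that tend to zero in $L^2$. Hence $\int\chi^2B\wedge B=o(r)$. With $Q=\int\chi^2|\Omega-q(\Psi)|^2$ we get
\[
\int\chi^2|B|^2=2\int\chi^2|B^+|^2+o(r)=\tfrac12r^2Q+o(r).
\]
By \eqref{eq:pot} and the Cauchy--Schwarz inequality, $\int\chi^2f\,|1-|\alpha|^2|\,|B|\leq\frac r2Q+o(1)$. Now \eqref{eq:jac} and \eqref{eq:cal} imply
\[
\int\chi^2f\,\rmd\|T\|\leq\int_T\chi^2\Omega .
\]
By Wirtinger's inequality the oriented tangent planes of $T$ are complex lines. So $T$ is a curve. The same expansion bounds the right hand side of \eqref{eq:cal} by $\int\chi^2(|\nabla\Psi|^2+\frac r2|\Omega-q(\Psi)|^2)+o(1)$. A partition of unity and \eqref{eq:energy} give $\int_T\Omega<\infty$.
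\end{proof}

\subsection{The trivial solution and gluing\label{subsec:glue}}

We quote two results.

{\bf (T)} Let $\lambda_0$ be a non-degenerate contact form on $Y$ with an adapted metric. Give $S^1\times Y$ the product metric and $\Omega=\rmd s\wedge\lambda_0+*\lambda_0$. For a suitable bounded $\varpi$, every sufficiently small $\hbar>0$ and all large $r$, exactly one gauge class of monopoles satisfies $\int B\wedge\Omega<\hbar$, and it is regular.

Indeed, the equations are the gradient flow of a gauge invariant functional on $Y$, so all solutions are pulled back from $Y$. There they are Taubes's equations. Below the least period of $\lambda_0$ the only orbit set is the empty one, and the claim is \cite[Theorem 4.2]{taub10}, see also \cite[Section 3]{ht13}.

{\bf (G)} Let $W^\circ$ be a closed connected manifold as above with $2m$ marked points. Suppose that near each of them the metric is a cap of positive scalar curvature with a round cylindrical collar, and that the total perturbation $\frac r2\Omega+\varpi$ vanishes there. Stretching the collars to length $N$ gives $W^\circ(N)$, and in the limit a manifold $W^\circ(\infty)$ with cylindrical ends. Discarding the caps and joining the collars in pairs gives $W^{\#}(N)$. Away from the collars the data may depend on $N$, provided they converge. Then the following holds for fixed $r$.
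\begin{enumerate}
\item As $N\to\infty$, monopoles on $W^\circ(N)$ or $W^\#(N)$ subconverge on compact sets to finite energy monopoles on $W^\circ(\infty)$.
\item For a generic perturbation the irreducible ones among the latter form a manifold $\NN$ of dimension $b_1(W^\circ)-1$.
\item Near any point of $\NN$, and for large $N$, the moduli space of $W^\circ(N)$ is identified with $\NN$, and that of $W^\#(N)$ with a $T^m$-bundle over $\NN$. This holds uniformly over compact sets. The holonomies of $a$ along $m$ loops dual to the joined collars map each fibre to $T^m$ with degree $\pm1$.
\end{enumerate}
This is the standard gluing theory along $S^3$, see \cite[Chapter 4]{nico00} and \cite{os00}.

\section{The cobordisms\label{sec:cob}}

We modify the cylinder in four stages. Here $\kappa$ denotes various cut-off functions.

\subsection{Necks}

On $\C^2$ put $\mu_j=\pi|z_j|^2$ and $\varrho=\mu_1+\mu_2$, and let $\theta_j\in\R/\Z$ be the angles. Write
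\[
\Omega_\pm=\rmd\mu_1\wedge\rmd\theta_1\pm\rmd\mu_2\wedge\rmd\theta_2 .
\]
For $c>0$ the inversion $\iota(z)=\sqrt c\,z/\varrho$ is conformal and reverses orientation. So $\iota^*\Omega_-$ is closed and self-dual. We call it the {\bf dipole} of strength $c$. In the oriented coordinates $y=(\iota_1,\bar\iota_2)$ it is the standard form $\Omega_+$. We write $\varrho_y=\pi|y|^2=c/\varrho$. The metric $(1+\sqrt c/\varrho)^2|\rmd z|^2$ is scalar flat and has the same expression in $y$. It joins two asymptotically flat regions by a {\bf neck}. The region where $y$ is large is the {\bf reservoir}. We have
\[
\Omega_++\iota^*\Omega_-=\rmd\mu\wedge\rmd\theta_1+\rmd G\wedge\rmd\theta_2,\qquad
\mu=\mu_1(1+p),\quad G=\mu_2(1-p),
\]
where $p=c/\varrho^2$. The square of this form is $\big((1-p)^2+4p\mu_2/\varrho\big)\Omega_+^2$. So it vanishes exactly along the circle
\[
Z=\{z_2=0,\ \mu_1=\sqrt c\},
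\]
and near $Z$ its norm is comparable to the distance from $Z$. Put $\mu_*=2\sqrt c$. Then $\mu\geq\mu_*$ on $\{z_2=0\}$, and the forms $(\mu-\mu_*)\rmd\theta_1$ and $G\,\rmd\theta_2$ vanish to second order along $Z$.

The forms $\rmd\theta_1$ and $\rmd\theta_2$ are orthogonal to each other and to the $\rmd\mu_j$. Self-duality therefore forces $\rmd G\wedge\rmd\theta_2=*(\rmd\mu\wedge\rmd\theta_1)$. Off $Z$ both summands are thus non-negative on complex lines, and their kernels are complex lines.

\subsection{The first neck\label{subsec:first}}

Choose neighbourhoods $U''\Subset U'\Subset U$ of the centre of the flow box, and $R_0>0$ with $\{\varrho\leq2R_0\}\subset(-\frac12,\frac12)\times U''$. We may assume $\lambda=\mu_1\rmd\theta_1$ on $U'$. Let $\kappa=1$ on $[0,R_0]$ and $\kappa=0$ on $[2R_0,\infty)$, and redefine
\[
\mu=\mu_1\big(\kappa(\varrho_y)+\kappa(\varrho)p\big),\qquad
G=\mu_2\big(\kappa(\varrho_y)-\kappa(\varrho)p\big).
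\]
For small $c$ the form $\Omega=\rmd\mu\wedge\rmd\theta_1+\rmd G\wedge\rmd\theta_2$ is close to the standard one in the two cut-off zones, and still $\mu\geq\mu_*$ on $\{z_2=0\}$. In these zones choose a metric, tending to the flat one as $c\to0$, for which the two summands are Hodge dual.

Remove $\{\varrho_y\geq5R_0\}$ and the origin from the cylinder, and insert these data. The result is called $W'$. It agrees with the cylinder outside $\{\varrho\leq2R_0\}$, and it is standard on $\{2R_0\leq\varrho_y<5R_0\}$. Let $\vartheta_0$ be the one-form that equals $\mu\,\rmd\theta_1$ on the inserted part and $\lambda$ elsewhere. Then $\rmd\vartheta_0$ is non-negative on complex lines. Its kernel is a complex line, which we call {\bf vertical}.

{\bf Stage I} consists of these data for $c\in[0,c_*]$. Here $c=0$ stands for the cylinder together with a separate flat ball. The small constant $c_*$ depends only on the cylinder and will be fixed in Section \ref{subsec:conf}. In all later stages $c=c_*$.

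\begin{lem}
\label{lem:tame}
There is a one-form $\vartheta$ on $W'$ such that $\Theta=\rmd\vartheta$ is positive on all complex lines off $Z$, and $\Theta\geq\omega/2$ on complex lines over $\{|s|\geq2\}$. Near $Z$ we have $\vartheta=\mu\,\rmd\theta_1+tG\,\rmd\theta_2$ for some $t\in(0,1]$.
\end{lem}

\begin{proof}
We first construct a one-form $\Xi$ whose differential is positive on vertical lines. On $\{|s|\leq1\}$ start with $(s+3)\eta$. Over the flow box this differs from $\mu_2\rmd\theta_2$ by an exact form. So after adding an exact form supported near $\{\varrho\leq2R_0\}$ we can continue it over the neck by $G\,\rmd\theta_2$. Call the result $\Xi_0$.

Let $\nu$ be a closed one-form on the punctured $z_2$-rectangle $[-1,1]\times[-a,a]\setminus\{0\}$ with the following properties. It equals $\rmd\theta_2$ on $\{\mu_2\leq2R_0\}$. Near $s=1$ it equals $b(\tau)\rmd\tau$, where $b\geq0$ is a bump function of integral one. It vanishes near the rest of the boundary. Let $h\geq0$ be a non-zero smooth function with support in $[0,\mu_*)$. The form $h(\mu)\nu$ is smooth because $\mu\geq\mu_*$ on $\{z_2=0\}$. It vanishes near $Z$, and its differential vanishes on vertical lines. Put $\Xi=\Xi_0-h(\mu)\nu$.

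At $s=1$ we have $\Xi=4\eta-hb\,\rmd\tau$. By minimality the averages of $hb$ over orbit segments of some fixed length are everywhere positive. A function differs from such an average by a derivative along $X$. So we can multiply $h$ by a large constant and add an exact form to $\Xi$ to achieve $\Xi(X)<-2$ at $s=1$. At $s=-1$ we have $\Xi=2\eta$. Now continue $\Xi$ over $\{|s|\geq1\}$ as a path of one-forms on $Y$ with $\partial_s\Xi(X)>0$, in such a way that
\[
\Xi=-\operatorname{sign}(s)\,\rme^{-C(|s|-2)}\eta\qquad\text{for }|s|\geq2 .
\]

Put $\vartheta=\vartheta_0+t\Xi$. For large $C$ and small $t$ the required inequalities hold over $\{|s|\geq2\}$, because $|\rmd\eta|$ is bounded by a multiple of $\rmd s\wedge\eta+\omega$ on complex lines. Near $Z$ we have $\Theta\geq t\Omega$ on complex lines. On the remaining relatively compact set, $\rmd\vartheta_0$ is positive on all complex lines except the vertical ones, where $\rmd\Xi$ is positive. So $\Theta$ is positive for small $t$.
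\end{proof}

\subsection{Poles\label{subsec:poles}}

Put $u=s-10$ and $V=\{|u|\leq4\}$. The form $\Theta$ is symplectic near $V$. We regard $V$ as a neighbourhood of the equator of $S^4$ and extend metrics from $V$ to $S^4$ in a fixed way. Since $b_2(S^4)=0$, every anti-self-dual current $\zeta$ is the anti-self-dual part of a unique exact current $\GG_g(\zeta)$.

Let $\kappa$ vanish for $|u|\leq1$ and equal $1$ for $|u|\geq\frac32$. If $\Theta$ is self-dual for $g$, then the anti-self-dual part $\zeta_0$ of $\rmd(\kappa\vartheta)$ is supported in the shells $\{1\leq|u|\leq\frac32\}$, and
\begin{equation}
\label{eq:green}
\GG_g(\zeta_0)=\rmd\big((\kappa-1)\vartheta\big).
\end{equation}

\begin{lem}
\label{lem:runge}
Let $\varepsilon>0$. There are a $\Theta$-compatible metric $g$ on $V$, points $x_1,\ldots,x_k$ in the shells near which $g$ is flat, and non-zero anti-self-dual vectors $v_i$ at $x_i$, with the following property. Put $\zeta=\sum v_i\delta_{x_i}$. For every metric $g'$ that agrees with $g$ outside $\{|u|<\frac12\}$, the form $\GG_{g'}(\zeta_0-\zeta)$ has $C^1$-norm less than $\varepsilon$ on $\{2\leq|u|\leq3\}$.
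\end{lem}

\begin{proof}
Start with any compatible metric. Divide the shells into small cells, choose a point $x_i$ in each, and let $\zeta$ be the corresponding Riemann sum for $\zeta_0$. Omit the points with $v_i=0$. Using Darboux charts, make the metric flat near the $x_i$ without changing it at these points. This can be done in arbitrarily small balls, keeping the Lipschitz norm of the metric bounded independently of the cells.

Let $\varphi$ be a self-dual test form supported in $\{\frac74<|u|<4\}$. There is an exact form $\varphi+\psi$ on $S^4$ with $\psi$ anti-self-dual, and $\|\psi\|_{L^2}=\|\varphi\|_{L^2}$ by Stokes's theorem. Near the shells $\psi$ is closed. Elliptic estimates for Lipschitz coefficients bound its $C^{1/2}$-norm on the shells by $C\|\varphi\|_{L^2}$, with $C$ independent of the cells and of $g'$. The product of two exact forms integrates to zero, so
\[
\Big|\int\GG_{g'}(\zeta_0-\zeta)\wedge\varphi\Big|=\Big|\int(\zeta_0-\zeta)\wedge\psi\Big|\leq C\,(\text{mesh})^{1/2}\,\|\varphi\|_{L^2}.
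\]
Hence $\GG_{g'}(\zeta_0-\zeta)$ is $L^2$-small on $\{\frac74<|u|<4\}$. It is closed and self-dual there, so it is $C^1$-small on $\{2\leq|u|\leq3\}$.
\end{proof}

{\bf Stage II} is a homotopy of the metric and of the nowhere vanishing form $\Omega$ on $\{|u|<5\}$. The almost complex structures remain tamed by $\Theta$. At its end we have $\Omega=\Theta$ on $V$, with the metric $g$ of Lemma \ref{lem:runge}.

In {\bf Stage III} we use on $V$ the forms
\[
\Theta+\sigma\,\GG_g(\zeta),\qquad\sigma\in[0,1].
\]
In {\bf Stage IV} we use the forms
\[
\rmd(\kappa\vartheta)-\GG_{g'}(\zeta_0-\zeta).
\]
Here $g'$ first runs from $g$ to a metric that is a round cylinder near $\{u=0\}$, and then this cylinder is stretched to arbitrary length. By \eqref{eq:green} the two stages fit together.

All these forms are closed and self-dual away from the $x_i$. They are $\varepsilon$-close to $\Theta$ on $\{2\leq|u|\leq3\}$. For small $\varepsilon$ we interpolate there to $\Theta$ through symplectic forms, by cutting off a primitive of the difference, and we adjust the metric to keep the form self-dual.

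It remains to treat the poles. For a constant anti-self-dual form $v$ on $\R^4$, the current $\rmd(|x|^{-4}i_xv)$ is a dipole off the origin, and its anti-self-dual part is a non-zero multiple of $v\delta_0$. So in suitable flat coordinates at $x_i$ our form is the sum of a dipole of strength $\sigma c_i$, $c_i>0$, and a smooth closed self-dual form. (In Stage IV, $\sigma=1$.) Subtract cut-offs of these currents and use $\|\GG_{g'}(\cdot)\|_{L^2}=\sqrt2\,\|\cdot\|_{L^2}$. This shows that the smooth summand is bounded uniformly in $\sigma$ and $g'$, and that the whole form is uniformly bounded in $L^2$ away from the poles.

Multiply the metric near $x_i$ by a cut-off of the factor $(1+\sqrt{\sigma c_i}/\varrho)^2$. This creates a neck and a reservoir, in which the smooth summand is $O(\varrho_y^{-2})$. For large $R_i$ we can therefore interpolate on $\{R_i\leq\varrho_y\leq2R_i\}$ to the standard flat data, keeping the form closed and self-dual. We remove $\{\varrho_y\geq5R_i\}$. When a neck is absent, its reservoir is a separate flat ball.

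The {\bf core} of Stages III and IV is the union of $\{|u|\leq3\}$, the $k$ necks, and the sets $\{\varrho_y\leq2R_i\}$, $i\geq1$. Outside the core the data are those at the end of Stage II. Fix a cut-off function $\chi$ that equals $1$ near the core and is supported in $\{|u|<4\}\cup\bigcup_{i\geq1}\{\varrho_y<3R_i\}$.

\subsection{Closing up\label{subsec:close}}

Let $K>20$, and let $W_0$ be the quotient of the cylinder by translation by $2K+10$, with $|s|\leq K+5$. Choose $k+1$ disjoint small round balls in $(K+3,K+4)\times U$. Multiply the metric and the two-form by a positive function, equal to $1$ for $|s|\leq K+2$, so that these balls become the standard balls $\{\varrho_y\leq5R_i\}$, $0\leq i\leq k$.

Now replace $\{|s|<K+2\}$ and the balls by the corresponding parts of $W'$ with its reservoirs. This gives a closed manifold $W$ with a metric and a self-dual form $\Omega$. If $m\in\{0,1,k+1\}$ necks are present, then $W$ is a connected sum of $m+1$ copies of $S^1\times S^3$. Throughout all stages $\Omega$ and $\scal^-$ are bounded in $L^2$. Their norms on $\supp\chi$ are bounded independently of $K$.

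To apply (G) we allow one more modification, depending on $r$. Near a neck of diameter less than $1/r$, or near the two points at which a neck is about to be attached, we may change the metric conformally within distance $1/r$ so that it contains long round cylinders. With conformal factors that are superharmonic near these points, this can be done through metrics for which $\|\scal^-\|_{L^2}$ grows by at most $1$. It affects neither the self-duality nor the $L^2$-norm of $\Omega$. At the poles we count this modification as part of Stage III.

\section{Proof of Theorem \ref{thm:main}\label{sec:proof}}

\subsection{Confinement\label{subsec:conf}}

Consider the regions
\[
\FF=\{|s|\geq K\}\setminus\bigcup_i\{\varrho_y<3R_i\},\qquad
\FF'=\{|s|\geq K+1\}\setminus\bigcup_i\{\varrho_y<4R_i\}
\]
of $W_0$. Choose a smooth function $w\geq0$ that equals $1$ on $\FF$ and is supported in $\{|s|>K-1\}\setminus\bigcup_i\{\varrho_y\leq2R_i\}$. On $\supp w$ the data are the same in all stages. Put
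\[
\EE_w=\int w\,B\wedge\Omega .
\]

\begin{prop}
\label{prop:conf}
For small $c_*$ and large $K$ the following holds, for all sufficiently small $\hbar>0$, sufficiently large $A$, and then sufficiently large $r$. In all four stages, and for $\|\varpi\|_{L^2}\leq1$, every monopole with $\EE_w\leq2\hbar$ and $\EE\leq2A$ satisfies $\EE_w<\hbar/2$ and $\EE<A/2$.
\end{prop}

\begin{proof}
Consider a sequence of monopoles with $r\to\infty$, $\EE_w\leq2\hbar$ and $\EE\leq2A$. We may assume that they belong to one stage and, in Stages I and II, that the parameters converge. Proposition \ref{prop:limit} gives a limit curve $T$. It is defined in the complement of $Z$, and in Stages III and IV also of the core. If $c\to0$ in Stage I, then $Z$ is to be replaced by the two points at which the neck is attached. It suffices to show that $T$ misses $\supp w$ and that $\limsup\EE$ is bounded independently of $A$.

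{\it Step 1: the far region.} We have $2\pi\int_Tw\,\Omega\leq2\hbar$. For small $\hbar$, monotonicity shows that $T$ misses $\FF'$. The function $\varrho_y$ is strictly plurisubharmonic on $\{2R_i<\varrho_y<5R_i\}$. By the maximum principle $T$ misses these shells too. In particular, $T$ restricts to a curve of bounded height on each of the two ends of $W'$.

{\it Step 2: an area bound.} Let $\vartheta'=\vartheta_0$ in Stage I and $\vartheta'=\vartheta$ in Stage II, and put $\chi=0$ in these stages. In Stages III and IV let $\vartheta'$ be a one-form with $\rmd\vartheta'=\Omega$ on $\supp\chi$. We take it equal to $\vartheta$ outside the core and the new reservoirs, and standard on their shells. This is possible because the relevant regions have no first or second cohomology. We claim that
\begin{equation}
\label{eq:area}
2\pi\int_T(1-\chi^2)\,\rmd\vartheta'\leq C_*\mu_*+L_\chi .
\end{equation}
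Here $C_*$ is a universal constant, $L_\chi$ is independent of $K$, $\hbar$ and $A$, and $L_\chi=0$ if $\chi=0$.

Cut off $\vartheta'$ inside $\FF'$, so that it extends to $W$. Near $Z$ replace it by
\[
\mu_*\rmd\theta_1+\kappa_\delta\,(\vartheta'-\mu_*\rmd\theta_1),
\]
where $\kappa_\delta$ vanishes within distance $\delta$ of $Z$ and equals $1$ beyond $2\delta$. Let $\Theta_\delta$ be the differential of the resulting form. Since $\int F\wedge\Theta_\delta=0$,
\[
2\pi\int_T(1-\chi^2)\Theta_\delta=-\lim\int\chi^2F\wedge\Omega-\int(1-\chi^2)F_0\wedge\Theta_\delta .
\]
The first term on the right is bounded above by \eqref{eq:core}, independently of $K$ and $A$. By Stokes's theorem the second term is, up to signs, the sum of $\int\rmd(\chi^2)\wedge F_0\wedge\vartheta'$ and $\mu_*\int_{S^2}F_0$, where $S^2$ is a small sphere linking $Z$. The former involves only fixed data. The integral in the latter is $\pi$ times a Chern number that does not depend on $c$.

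Finally, $\vartheta'-\mu_*\rmd\theta_1$ vanishes to second order along $Z$. So $\Theta_\delta-\rmd\vartheta'$ is bounded by $C|\Omega|$ on the $2\delta$-neighbourhood of $Z$. As $\int_T\Omega<\infty$, letting $\delta\to0$ proves \eqref{eq:area}. If $c\to0$, we instead cut off $\vartheta_0$ near the two points, where its limit vanishes. The same argument then gives $\int_T\rmd\vartheta_0=0$.

{\it Step 3: Stage I.} By \eqref{eq:area} the energy of $T$ outside $\{\varrho\leq2R_0\}$ is at most $C_*\sqrt{c_*}/\pi$. Suppose that $T$ had maximal height $b\geq1$. Lemma \ref{lem:growth} would bound its area over $[b-\frac12,b]$ by a constant times this energy. For small $c_*$ this contradicts monotonicity. The same applies to the negative end, so $T\cap\{|s|\geq1\}$ is empty outside the reservoirs.

Now use Lemma \ref{lem:growth} with a cut-off function that equals $1$ near $Y\setminus U'$ and vanishes near $\overline{U''}$. In the same way it shows that $T$ misses $[-1,1]\times(Y\setminus U')$ for small $c_*$. This fixes $c_*$. Thus $T$ lies in the union of $(-1,1)\times U'$, the neck and the sets $\{\varrho_y\leq2R_i\}$. In particular it misses $\supp w$.

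{\it Step 4: Stages II to IV.} The form $\Theta$ tames $J$ wherever it is used in \eqref{eq:area}. So by Lemma \ref{lem:tame} there is $L$, independent of $K$, $\hbar$ and $A$, that bounds the energy of $T$ on $\{|s|>15\}$ and its area on $\{15<|s|<18\}$. Let $K_0$ be given by Proposition \ref{prop:height} for both ends, and fix $K>K_0+20$. Then $T$ misses $\supp w$.

{\it Step 5: the bound on $\EE$.} The form $\Omega$ is exact near the first neck, near the reservoirs, and in Stages III and IV near the core. In Stage I it is also exact near $[-1,1]\times\overline{U'}$. Cutting off primitives gives a closed form $\tilde\Theta$ on $W$ that equals $\Omega$ on these sets. Then
\[
\EE=\int F\wedge(\Omega-\tilde\Theta)\longrightarrow2\pi\int_T(\Omega-\tilde\Theta)+\int F_0\wedge(\Omega-\tilde\Theta).
\]
In Stage I the integral over $T$ vanishes. In the other stages it is bounded by means of \eqref{eq:area}. So the limit is bounded independently of $A$.
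\end{proof}

\subsection{The degree}

Fix constants as in Proposition \ref{prop:conf}, and let $\MM$ be the set of gauge classes of monopoles with $\EE_w<\hbar$ and $\EE<A$. By the proposition $\MM$ is open and closed in the full moduli space, which is compact. For large $r$ it contains no reducibles, by \eqref{eq:energy}. For generic $\varpi$ it is therefore a closed manifold of dimension $b_1(W)-1=m$.

For each neck choose a loop that passes through it once, avoids the other necks, and avoids the sphere $\{u=0\}$. The holonomies of $a$ along these loops define a map $\MM\to T^m$. Let $\deg\MM\in\Z/2$ be its degree; for $m=0$ this is the number of points of $\MM$. By Proposition \ref{prop:conf} and the usual cobordism argument, $\deg\MM$ is constant along any path of our data on a fixed manifold.

{\it The degree is $1$ on $W_0$.} The vector field $X$ is homotopic, through nowhere vanishing vector fields, to the Reeb field of a non-degenerate contact form \cite[Section 4.3]{geig08}. So the data on $W_0$ can be deformed to the data in (T), through nowhere vanishing forms $\Omega$ and bounded $\varpi$. We take $\hbar$ so small that (T) applies and that no non-empty curve along this compact family has $2\pi\int_T\Omega\leq2\hbar$. By Proposition \ref{prop:limit}, for large $r$ no monopole along the family has $\int B\wedge\Omega\in[\hbar/2,2\hbar]$. Hence the number of monopoles on $W_0$ with $\int B\wedge\Omega<\hbar$ is odd for generic $\varpi$.

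For large $A$ and $r$ these monopoles are exactly the elements of $\MM$. Indeed, under either condition the limit curve is empty. For $\MM$ this follows from Step 3, because flat balls and flow boxes contain no compact curves. So $\EE_w$ and $\int B\wedge\Omega$ tend to zero under either condition, and $\EE$ tends to $\int F_0\wedge\Omega$.

{\it Attaching necks preserves the degree.} From now on $r$ is fixed. Consider $c\to0$ in Stage I, or $\sigma\to0$ in Stage III. The forms $\Omega$ converge away from the new necks. Their $L^2$-norms on small neighbourhoods of the necks are uniformly small. So we can use $\varpi$, with $\|\varpi\|_{L^2}\leq1$, to make the total perturbation vanish on such neighbourhoods and be generic elsewhere. After the conformal modification of Section \ref{subsec:close} we are in the situation of (G).

The functionals $\EE_w$ and $\EE$ are continuous under the convergence in (G), since $F$ is bounded in $L^2$. By (G)(3) the gap in Proposition \ref{prop:conf} carries over to $W^\circ(\infty)$. So our two conditions cut out a compact open subset $\NN_0$ of $\NN$. For large $N$ the space $\MM$ is a copy of $\NN_0$ before the necks are attached, and a torus bundle over $\NN_0$ afterwards. The new holonomies have degree $\pm1$ on the fibres, and the old ones converge to those on $\NN_0$. Hence the degree is unchanged.

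It follows that $\deg\MM=1$ in all four stages.

{\it The degree is $0$ at the end of Stage IV.} Let the length $N$ of the round cylinder at $\{u=0\}$ tend to infinity. The forms $\Omega$ are bounded in $L^2$, and on this cylinder they are closed and self-dual. Because $H^2(S^3)=0$, separation of variables shows that they decay exponentially towards its middle. A subsequence converges on compact subsets of the limit manifold $W^\circ(\infty)$. Here $W^\circ$ is obtained from $W$ by cutting along $\{u=0\}$ and capping off. It is connected, and $b_1(W^\circ)=k+1$.

Choose a generic compactly supported perturbation on $W^\circ(\infty)$ at $L^2$-distance less than $\frac12$ from the limit of $\frac r2\Omega$. For large $N$ it is of the form $\frac r2\Omega+\varpi$ with $\|\varpi\|_{L^2}\leq1$. Limits of elements of $\MM$ are irreducible by \eqref{eq:energy}. By (G)(1) and (G)(2) they lie in a manifold $\NN$ of dimension $k$.

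Our $k+1$ loops avoid $\{u=0\}$, so the holonomy map to $T^{k+1}$ is defined on $\NN$. By Sard's theorem it misses a point. By (G)(1) the holonomy map on $\MM$ misses the same point for large $N$. Therefore $\deg\MM=0$.

This contradiction shows that the flow of $X$ is not minimal.\hfill Q.E.D.

\begin{thebibliography}{99}

\bibitem{fh23} J.~W.~Fish and H.~Hofer, Feral curves and minimal sets, Ann. of Math. (2) 197 (2023), 533--738.

\bibitem{gs09} D.~T.~Gay and M.~Symington, Toric structures on near-symplectic 4-manifolds, J. Eur. Math. Soc. 11 (2009), 487--520.

\bibitem{geig08} H.~Geiges, An introduction to contact topology, Cambridge University Press, 2008.

\bibitem{gott58} W.~H.~Gottschalk, Minimal sets: an introduction to topological dynamics, Bull. Amer. Math. Soc. 64 (1958), 336--351.

\bibitem{hedl36} G.~A.~Hedlund, Fuchsian groups and transitive horocycles, Duke Math. J. 2 (1936), 530--542.

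\bibitem{hofe93} H.~Hofer, Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three, Invent. Math. 114 (1993), 515--563.

\bibitem{ht13} M.~Hutchings and C.~H.~Taubes, Proof of the Arnold chord conjecture in three dimensions, II, Geom. Topol. 17 (2013), 2601--2688.

\bibitem{km97} P.~B.~Kronheimer and T.~S.~Mrowka, Monopoles and contact structures, Invent. Math. 130 (1997), 209--255.

\bibitem{kupe96} G.~Kuperberg, A volume-preserving counterexample to the Seifert conjecture, Comment. Math. Helv. 71 (1996), 70--97.

\bibitem{kupe94} K.~Kuperberg, A smooth counterexample to the Seifert conjecture, Ann. of Math. (2) 140 (1994), 723--732.

\bibitem{nico00} L.~I.~Nicolaescu, Notes on Seiberg--Witten theory, Grad. Stud. Math. 28, Amer. Math. Soc., 2000.

\bibitem{os00} P.~Ozsv\'ath and Z.~Szab\'o, Higher type adjunction inequalities in Seiberg--Witten theory, J. Differential Geom. 55 (2000), 385--440.

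\bibitem{pps24} D.~Parise, A.~Pigati and D.~Stern, Convergence of the self-dual $U(1)$-Yang--Mills--Higgs energies to the $(n-2)$-area functional, Comm. Pure Appl. Math. 77 (2024), 670--730.

\bibitem{pras24} R.~Prasad, High-dimensional families of holomorphic curves and three-dimensional energy surfaces, arXiv:2405.01106.

\bibitem{rt09} T.~Rivi\`ere and G.~Tian, The singular set of 1-1 integral currents, Ann. of Math. (2) 169 (2009), 741--794.

\bibitem{smal00} S.~Smale, Mathematical problems for the next century, in: Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, 271--294.

\bibitem{sz17} S.~Suhr and K.~Zehmisch, Polyfolds, cobordisms, and the strong Weinstein conjecture, Adv. Math. 305 (2017), 1250--1267.

\bibitem{taub96} C.~H.~Taubes, $\mathrm{SW}\Rightarrow\mathrm{Gr}$: from the Seiberg--Witten equations to pseudo-holomorphic curves, J. Amer. Math. Soc. 9 (1996), 845--918.

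\bibitem{taub99} C.~H.~Taubes, Seiberg--Witten invariants and pseudo-holomorphic subvarieties for self-dual, harmonic 2-forms, Geom. Topol. 3 (1999), 167--210.

\bibitem{taub07} C.~H.~Taubes, The Seiberg--Witten equations and the Weinstein conjecture, Geom. Topol. 11 (2007), 2117--2202.

\bibitem{taub09} C.~H.~Taubes, An observation concerning uniquely ergodic vector fields in 3-manifolds, J. G\"okova Geom. Topol. 3 (2009), 9--21.

\bibitem{taub10} C.~H.~Taubes, Embedded contact homology and Seiberg--Witten Floer cohomology I, Geom. Topol. 14 (2010), 2497--2581.

\end{thebibliography}

\end{document}
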